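\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ima}{Im}

\begin{document}

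\title[Regularity of $K$-finite matrix coefficients at every point]{Regularity of $K$-finite matrix coefficients at every point of a symmetric pair}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(G,K)$ be a symmetric pair of compact or noncompact type. For each $g\in G$, singular or not, we determine the largest $\kappa(g)$ such that all $K$-finite matrix coefficients of unitary representations of $G$ are of class $C^{\kappa(g)}$ near $g$. The same exponent is valid for all continuous representations on Hilbert spaces. At the regular points of a compact pair, this proves a conjecture of Dumas. For bi-invariant coefficients we also obtain an estimate which is uniform across the singular strata. It follows from the root-by-root bound on spherical functions predicted by stationary phase, which we prove on every symmetric space of compact type, on bounded subsets of every symmetric space of noncompact type, and for the Dunkl kernel.
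\end{abstract}
\maketitle

\section{Introduction}
Finiteness under a compact subgroup $K$ forces the matrix coefficients of a Lie group $G$ to have some smoothness. The purpose of this paper is to determine how much, when $(G,K)$ is a symmetric pair. The question goes back to Lafforgue \cite{Laf}, whose proof of strong property (T) for $SL(3,\R)$ rests on a $\frac12$-H\"older estimate for the pair $(SO(3),SO(2))$.

We treat two cases together. The pair is of \emph{noncompact type} if $G$ is connected, noncompact and semisimple with finite center, and $K$ is a maximal compact subgroup. It is of \emph{compact type} if $G$ is compact, semisimple and simply connected, and $K$ is the fixed group of a nontrivial involution. Let $\Sigma\subset\fa^*\simeq\fa$ be the restricted root system, with multiplicities $m(\alpha)$ and Weyl group $W$ (see Section \ref{sec:pairs}). For $H\in\fa$, put
\[
a_H=\exp H,\ \ \sn=\sinh\quad\text{(noncompact type)},\qquad a_H=\exp iH,\ \ \sn=\sin\quad\text{(compact type)}.
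\]
Every $g\in G$ lies in some double coset $Ka_HK$, and we define
\[
n(H,\lambda)=\sum_{\substack{\alpha\in\Sigma^+\\ \sn(\alpha(H))\ip{\alpha}{\lambda}\neq0}}m(\alpha),\qquad
\kappa(g)=\frac12\min_{\lambda\in\fa\setminus\{0\}}n(H,\lambda).
\]
The regular set $G_r$ is defined by the condition that $\sn\alpha(H)\ne0$ for all roots. There $\kappa(g)$ takes a constant value $\kappa(G)$.

Dumas \cite{Du2} proved that, in noncompact type, $C^{\kappa(G)}$ is the optimal regularity on $G_r$ of $K$-finite coefficients of unitary representations. He conjectured the same in compact type (\cite[Conjecture 1.3]{Du1}, \cite[Conjecture 5.9]{Du2}). He established the conjecture in rank one, for group manifolds and for a few further families. For a general compact pair, he showed that $\kappa(G)$ cannot be improved, and that it is valid on a part of $G_r$ close to $K$. Our main result removes all restrictions on the point, and also the assumption of unitarity.

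\begin{mainthm}\label{thmA}
Let $(G,K)$ be of compact or noncompact type and let $g\in G$.
\begin{enumerate}
\item There is a neighbourhood of $g$ on which every $K$-finite matrix coefficient of a continuous representation of $G$ on a Hilbert space is of class $C^{\kappa(g)}$.
\item There is a $K$-bi-invariant positive-definite function which is not of class $C^{\kappa'}$ on any neighbourhood of $g$, for any $\kappa'>\kappa(g)$.
\end{enumerate}
In particular, Dumas's conjecture holds for every pair of compact type.
\end{mainthm}

For example, in $SL(n,\R)$ we have $\kappa(g)=(n-p)/2$, where $p$ is the largest multiplicity of a singular value of $g$. (The edge connectivity of a complete multipartite graph is its minimal degree.) Thus coefficients can keep a positive regularity on the walls, which corrects \cite[Remark 4.7]{Du2}.

The proofs in \cite{Du2} use an integral formula for spherical functions, and in compact type this formula is only available in a convenient form near the identity. Our proof of (1) does not use spherical functions. We view a coefficient as a Schur multiplier, and averaging over a double coset as a Radon transform on $G$. We then apply H\"ormander's principle that the $L^2$ smoothing of such an operator is controlled by the rank of a mixed Hessian \cite{Ho71,Ho73}. This gives a statement for arbitrary Lie groups (Theorem \ref{thm:general}). Part (2) comes from a Mehler--Heine formula at an arbitrary point; the formula at the identity is due to Clerc \cite{Cl76}.

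Theorem \ref{thmA} does not say how the estimates degenerate between one stratum and the next. For bi-invariant coefficients, this is governed by the following bound on the spherical functions $\varphi_\lambda$.

\begin{mainthm}\label{thmB}
Let $A>0$. There is $C>0$ such that
\[
|\varphi_\lambda(a_H)|\le C\sum_{w\in W}\prod_{\alpha\in\Sigma^+}\bigl(1+|\sn(\alpha(H))\ip{\alpha}{w\lambda}|\bigr)^{-m(\alpha)/2}.
\]
In compact type this holds for all $H\in\fa$ and all spherical highest weights $\lambda$. In noncompact type it holds for $|H|\le A$ and all $\lambda\in\fa_\C$ with $|\Ima\lambda|\le A$.
\end{mainthm}

In noncompact type, Duistermaat, Kolk and Varadarajan \cite{DKV} obtained such a bound for $H$ in a compact equisingular set. Marshall \cite{Ma} obtained it when the direction of $\lambda$ stays away from the walls; in compact type, he also assumes $H$ small, and Clerc \cite{Cl88} treats regular $H$ and regular directions. Uniformity in both variables was proved for $SL(3,\R)$ by Li \cite{Li}, for complex groups by Brumley, Marshall, Matz and Peterson \cite{BMMP}, and for complex groups and compact group manifolds by Li and Zhang \cite{LZ}. The results for complex groups also cover $H\to\infty$, which we do not address. Along the way we prove the same bound for the Dunkl kernel, for all nonnegative multiplicities (Theorem \ref{thm:dunkl}). For a fixed regular spectral parameter, that bound is due to Langen \cite{Lan}.

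As in \cite{Op,RdJ,Lan}, we use the first-order system satisfied by the Weyl translates of an eigenfunction. Instead of integrating it along rays, we deduce from it that the eigenfunction is concentrated in frequency for the Dunkl transform of a local root system. This turns an $L^2$ bound into a pointwise bound without loss. Writing $\Delta_hf(H)=f(H+h)-f(H)$, we get the following consequence.

\begin{maincor}\label{corC}
Let $A>0$ and let $N\ge\frac12\dim G/K$ be an integer. There is $C>0$ with the following property. If $\varphi$ is a $K$-bi-invariant positive-definite function with $\varphi(e)=1$, and $f(H)=\varphi(a_H)$, then for $|H|\le A$ and $0<|h|\le1$,
\[
|\Delta_h^Nf(H)|\le C\max_{\nu\in\fa\setminus\{0\}}\prod_{\substack{\alpha\in\Sigma^+\\ \ip{\alpha}{\nu}\ne0}}\left(\frac{|h|}{|h|+|\sn\alpha(H)|}\right)^{m(\alpha)/2}.
\]
\end{maincor}
For fixed $H$, the right-hand side is of order $|h|^{\kappa(a_H)}$.

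\subsection*{Organisation of the paper}
Section \ref{sec:prelim} fixes the notation. The two parts of Theorem \ref{thmA} are proved in Sections \ref{sec:finite} and \ref{sec:opt}. Section \ref{sec:uniform}, which is independent of these two sections, contains the proofs of Theorem \ref{thmB} and Corollary \ref{corC}.

\section{Preliminaries}\label{sec:prelim}
\subsection{H\"older spaces and oscillatory integrals}
Let $\kappa\ge0$ and $r=\lfloor\kappa\rfloor$. A function is of class $C^\kappa$ if it is $C^r$ and, when $\kappa>r$, its derivatives of order $r$ are locally $(\kappa-r)$-H\"older in charts. This is the space $C^{(r,\kappa-r)}$ of \cite{Du2}. Such a function on $\R^n$ satisfies $\Delta_h^{r+1}f=O(|h|^\kappa)$ locally uniformly. We write $P\asymp Q$ when $P/Q$ is bounded above and below by positive constants.

\begin{lem}[H\"ormander]\label{lem:horm}
Let $\phi(x,z)$ be smooth and real near a compact set $L\subset\R^p\times\R^q$, with $\rank\partial_x\partial_z\phi\ge m$ on $L$. Let $b$ be smooth and supported in $L$. For $t\ge1$, the operator
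\[
f\longmapsto\int e^{it\phi(x,z)}b(x,z)f(z)\,dz
\]
has norm at most $Ct^{-m/2}$ from $L^2(\R^q)$ to $L^2(\R^p)$. The constant is uniform when $b$ is bounded in $C^\infty$ and $\phi$ depends smoothly on a parameter in a compact set.
\end{lem}
The case $p=q=m$ is in \cite{Ho73}. The general case follows by a partition of unity, after freezing the variables outside an invertible $m\times m$ minor. The same bound holds for functions with values in a Hilbert space.

\subsection{Symmetric pairs}\label{sec:pairs}
We refer to \cite{He1,He2} for this subsection and the next. The Lie algebra of $G$ is $\fg=\fk\oplus\epsilon\fp$, where $\fk\oplus\fp$ is a Cartan decomposition of a real semisimple Lie algebra, and $\epsilon=1$ in noncompact type, $\epsilon=i$ in compact type. Let $\fa\subset\fp$ be maximal abelian. We identify $\fa$ with $\fa^*$ by the Killing form $\ip{\cdot}{\cdot}$, and put $\rho=\frac12\sum_{\alpha\in\Sigma^+}m(\alpha)\alpha$. There are orthogonal decompositions
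\[
\fk=\mathfrak m\oplus\bigoplus_{\alpha\in\Sigma^+}\fk_\alpha,\qquad \fp=\fa\oplus\bigoplus_{\alpha\in\Sigma^+}\fp_\alpha,
\]
where $\mathfrak m$ centralises $\fa$. The spaces $\fk_\alpha$ and $\fp_\alpha$ have orthogonal bases $Z_{\alpha,j}$ and $X_{\alpha,j}$, $1\le j\le m(\alpha)$, with $[H,Z_{\alpha,j}]=\alpha(H)X_{\alpha,j}$ and $[H,X_{\alpha,j}]=\alpha(H)Z_{\alpha,j}$ for $H\in\fa$. Hence
\begin{equation}\label{eq:Ad}
\Ad(a_H)Z_{\alpha,j}=\sn'(\alpha(H))Z_{\alpha,j}+\epsilon\sn(\alpha(H))X_{\alpha,j}.
\end{equation}
Set
\[
\fk_H=\mathfrak m\oplus\bigoplus_{\sn\alpha(H)=0}\fk_\alpha,\qquad\fp_H=\fa\oplus\bigoplus_{\sn\alpha(H)=0}\fp_\alpha.
\]
By \eqref{eq:Ad}, $\fk_H=\fk\cap\Ad(a_H)\fk$, and $\epsilon\fp_H$ is the orthogonal complement of $\fk+\Ad(a_H)\fk$ in $\fg$. Let $K_H$ be the identity component of $K\cap a_HKa_H^{-1}$. The algebra $\fk_H\oplus\epsilon\fp_H$ is the fixed algebra of $\Ad(a_H^2)$, so it is reductive, and $\fa$ is maximal abelian in $\fp_H$. Therefore
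\begin{equation}\label{eq:conj}
\fp_H=\Ad(K_H)\fa.
\end{equation}
The group $K_H$ commutes with $a_H^2$, and with $a_H$ in noncompact type.

Let $\Lambda$ be the set of $\mu\in\fa$ such that $\ip{\mu}{\alpha}/\ip{\alpha}{\alpha}\in\N$ for all $\alpha\in\Sigma^+$. It is freely generated by the fundamental weights $\mu_1,\dots,\mu_\ell$. For every nonzero $\lambda\in\fa$ there is $\nu\in W\{\mu_1,\dots,\mu_\ell\}$ such that
\begin{equation}\label{eq:fund}
\ip{\alpha}{\nu}\ne0\ \Longrightarrow\ |\ip{\alpha}{\lambda}|\ge c|\lambda|\qquad(\alpha\in\Sigma),
\end{equation}
where $c>0$ depends only on $\Sigma$. Indeed, write $\lambda=w\sum t_i\mu_i$ with $t_i\ge0$, and take $\nu=w\mu_i$ with $t_i$ maximal.

\subsection{Spherical functions}
Let $\mathsf H$ be the Iwasawa projection onto $\fa$ of the noncompact group with Lie algebra $\fk\oplus\fp$. In noncompact type, the spherical functions are
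\begin{equation}\label{eq:HC}
\varphi_\lambda(g)=\int_Ke^{\ip{i\lambda-\rho}{\mathsf H(gk)}}\,dk,\qquad\lambda\in\fa_\C.
\end{equation}
They are positive-definite for real $\lambda$, and all the positive-definite ones satisfy $|\Ima\lambda|\le|\rho|$.

In compact type, the spherical functions $\varphi_\mu$ are indexed by the highest weights $\mu\in\Lambda$ of the spherical representations $\pi_\mu$, and are all positive-definite. They extend holomorphically to $G_\C$, and
\begin{equation}\label{eq:HCc}
\varphi_\mu(\exp H)=\int_Ke^{\ip{\mu}{\mathsf H(\exp(H)k)}}\,dk\qquad(H\in\fa).
\end{equation}
In both cases, a bi-invariant positive-definite function with $\varphi(e)=1$ is an average of positive-definite spherical functions against a probability measure (Bochner--Godement).

\section{\texorpdfstring{$K$}{K}-finite matrix coefficients}\label{sec:finite}
\subsection{A criterion for arbitrary Lie groups}
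In this subsection $G$ is any connected Lie group and $K$ is a closed subgroup. A \emph{coefficient} is a function $\varphi(g)=\ip{\pi(g)\xi}{\eta}$, where $\pi$ is a strongly continuous representation on a Hilbert space, which we may take separable. It is \emph{$K$-finite} if the functions $g\mapsto\varphi(k_1gk_2)$, $k_1,k_2\in K$, span a finite-dimensional space. This is the case when $\pi$ is unitary and $\xi,\eta$ are $K$-finite vectors.

Fix $g_0\in G$ and put $\fl=\Ad(g_0)\fk$. For $\omega\in\fg^*$ vanishing on $\fk+\fl$, consider the bilinear form
\[
B_\omega:\fl\times\fk\to\R,\qquad B_\omega(U,X)=\omega([U,X]).
\]

\begin{theorem}\label{thm:general}
Assume that $\fk+\fl\ne\fg$, and let $2\kappa$ be the smallest rank of $B_\omega$ for $\omega\neq0$. Then $g_0$ has a neighbourhood on which every $K$-finite coefficient is of class $C^\kappa$.
\end{theorem}

\begin{proof}
\emph{Step 1: the phase function.} Let $\fk'$ be a complement of $\fk\cap\fl$ in $\fk$, and let $\fs$ be a complement of $\fk+\fl$ in $\fg$. Put $d=\dim\fs$, and identify $\fs^*$ with the annihilator of $\fk+\fl$. An element $y$ near $e$ can be written uniquely as $e^Xe^Ze^Y$, with small $X\in\fk'$, $Z\in\fs$, $Y\in\fl$. We use the coordinates $y'=(X,Y)$ and $y''=Z$. Multiplying $y$ on the right by a small element of $\exp\fl$ does not change $y''$. For $U\in\fg$, let $U''$ be its component in $\fs$.

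For $x,g$ near $e$, the map $(X,Y)\mapsto(xe^Xge^Y)'$ is a diffeomorphism near $0$, since it is the identity when $x=g=e$. So there is a smooth $\fs$-valued function $S$ with
\begin{equation}\label{eq:S}
(xe^Xge^Y)''=S\bigl(x,(xe^Xge^Y)',g\bigr),\qquad S(e,y',e)=0.
\end{equation}
Put $\phi_g(x;y',\omega)=\omega(S(x,y',g))$ for $\omega\in\fs^*$. We claim that, for $(x,y',g)$ in some neighbourhood of $(e,0,e)$ and $\frac12\le|\omega|\le2$,
\begin{equation}\label{eq:rank}
\nabla_x\phi_g\ne0,\qquad\rank\partial_x\partial_{(y',\omega)}\phi_g\ge d+2\kappa.
\end{equation}
By compactness, it suffices to check this at $(e,0,e)$. Take $x=e^{tU}$, $g=e$ and $Y=0$ in \eqref{eq:S} and differentiate at $t=0$. This gives
\[
\partial_US(e,(X,0),e)=\frac{d}{dt}\Big|_{t=0}(e^{tU}e^X)''.
\]
At $X=0$ this equals $U''$, so $\nabla_x\phi_e=\omega\ne0$. If $U\in\fl$, then $(e^{tU}e^X)''=(\exp\Ad(e^{tU})X)''$, so the differential of the right-hand side at $X=0$ is $X\mapsto[U,X]''$. Thus the submatrix of the mixed Hessian with rows indexed by $\fl\oplus\fs$ and columns indexed by $\fk'\oplus\fs^*$ is
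\[
\begin{pmatrix}B_\omega|_{\fl\times\fk'}&0\\ *&\mathrm{Id}_d\end{pmatrix}.
\]
Since $B_\omega$ vanishes on $\fl\times(\fk\cap\fl)$, its rank is $d+\rank B_\omega$. This proves \eqref{eq:rank}.

We now fix a small coordinate ball $\Omega$ around $e$ in which $g$ will vary. All cutoff functions below have supports small enough for \eqref{eq:rank} to apply.

\emph{Step 2: reduction to a Radon transform.} Let $\varphi$ be a $K$-finite coefficient. The functions $g\mapsto\varphi(k_1gg_0k_2)$ span a finite-dimensional space $E$ of coefficients. It is stable under left translation by $K$ and right translation by $g_0Kg_0^{-1}$. Let $a\in C_c^\infty(\fk'\times\fl)$ be nonnegative with integral $1$. If its support is close enough to $0$, the operator
\[
\mathcal Mf(g)=\iint a(X,Y)f(e^Xge^Y)\,dX\,dY
\]
is close to the identity on $E$, hence invertible on $E$. So $\varphi(gg_0)=\mathcal Mf(g)$ for some coefficient $f(g)=\ip{\pi(g)\xi}{\eta}$.

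Put $u(y)=\pi(y)\xi$ and $v(x)=\pi(x^{-1})^*\eta$. Then $f(g)=\ip{u(xg)}{v(x)}$ for every $x$. We average this identity in $x$ against a bump function at $e$, and change variables from $(X,Y)$ to $y'$. We obtain, for $g\in\Omega$,
\[
\varphi(gg_0)=\ip{T_gu}{v}_{L^2},\qquad T_gu(x)=\int b(x,y',g)\,u\bigl(y',S(x,y',g)\bigr)\,dy',
\]
with $b$ smooth and compactly supported in $(x,y')$. Here $L^2$ refers to Lebesgue measure in our chart. After multiplication by cutoffs, we may assume that $u$ and $v$ have compact support in the chart. Then $u$ is continuous and $v$ is bounded and measurable, so both are in $L^2$.

\emph{Step 3: dyadic estimates.} Take a smooth partition $1=\beta_0(\theta)+\sum_{j\ge1}\beta(2^{-j}\theta)$ on $\fs^*$, with $\beta_0$ compactly supported and $\beta$ supported in $\frac12\le|\theta|\le2$. Let $P_j$ be the corresponding Fourier multipliers in the variable $y''$. Since $\sum P_ju$ converges uniformly to $u$,
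\[
\varphi(gg_0)=\sum_{j\ge0}f_j(g),\qquad f_j(g)=\ip{T_gP_ju}{v}_{L^2},
\]
and each $f_j$ is smooth. Let $\hat u(y',\theta)$ be the partial Fourier transform of $u$. Fix $j\ge1$, put $t=2^j$, and let $u_j$ be the $L^2$ norm of $\hat u$ on $\{t/2\le|\theta|\le2t\}$. For an amplitude $c(x,y',\omega)$, write
\[
I[c](x)=t^d\iint e^{it\phi_g(x;y',\omega)}c(x,y',\omega)\,\hat u(y',t\omega)\,dy'\,d\omega.
\]
For every multi-index $\gamma$, we have $\partial_g^\gamma T_gP_ju=t^{|\gamma|}I[c]$. The amplitude $c$ is bounded in $C^\infty$, uniformly in $j$ and $g$, and supported where \eqref{eq:rank} holds. For any such amplitude, Lemma \ref{lem:horm} gives
\[
\|I[c]\|_{L^2}\le Ct^d\,t^{-(d+2\kappa)/2}\,t^{-d/2}u_j=Ct^{-\kappa}u_j.
\]
A derivative in $x$ costs a factor $t$. In the other direction, with $c_p=-ic\,\partial_{x_p}\phi_g/|\nabla_x\phi_g|^2$ we have
\[
I[c]=t^{-1}\sum_p\bigl(\partial_{x_p}I[c_p]-I[\partial_{x_p}c_p]\bigr).
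\]
So the Sobolev norms satisfy $\|I[c]\|_{H^{\pm1}}\le Ct^{\pm1-\kappa}u_j$. It follows that $|\ip{I[c]}{v}|\le Ct^{-\kappa}u_jv_j$, where, for the full Fourier transform $\hat v$,
\[
v_j^2=\int\min\Bigl(\frac{1+|\zeta|}{t},\frac{t}{1+|\zeta|}\Bigr)^2\|\hat v(\zeta)\|^2\,d\zeta.
\]
Both $(u_j)$ and $(v_j)$ are square summable. We have proved
\[
\sup_\Omega|\partial^\gamma f_j|\le C_\gamma\,2^{j(|\gamma|-\kappa)}u_jv_j,\qquad\sum_ju_jv_j<\infty.
\]
Hence $\sum f_j$ converges in $C^r(\Omega)$, where $r=\lfloor\kappa\rfloor$. If $\delta=\kappa-r>0$, then for $g,g'\in\Omega$,
\[
|D^rf_j(g)-D^rf_j(g')|\le Cu_jv_j\min\bigl(2^{-j\delta},2^{j(1-\delta)}|g-g'|\bigr)\le Cu_jv_j|g-g'|^\delta.
\]
Summing over $j$ completes the proof.
\end{proof}

\subsection{The case of a symmetric pair}
\begin{proof}[Proof of Theorem \ref{thmA}(1)]
Translating by $K$, we may assume $g=a_H$. The forms $\omega$ vanishing on $\fk+\fl$ are $\omega=\epsilon\ip{\lambda}{\cdot}$ with $\lambda\in\fp_H$. The group $K_H$ preserves both $\fk$ and $\fl$, so by \eqref{eq:conj} it suffices to compute the rank of $B_\omega$ for $\lambda\in\fa$. For $Z,Z'\in\fk$,
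\[
B_\omega(\Ad(a_H)Z,Z')=-\epsilon\ip{[\lambda,Z']}{\Ad(a_H)Z}.
\]
This vanishes if $Z$ or $Z'$ is in $\mathfrak m$. By \eqref{eq:Ad}, it is diagonal in the basis $(Z_{\alpha,j})$, with entries $-\epsilon^2\ip{\alpha}{\lambda}\sn(\alpha(H))|X_{\alpha,j}|^2$. So $\rank B_\omega=n(H,\lambda)$, and Theorem \ref{thm:general} applies with $\kappa=\kappa(g)$. The computation also shows that $\kappa(g)$ does not depend on the choice of $H$.
\end{proof}

\section{Optimality}\label{sec:opt}
A spherical function may vanish at a given point for infinitely many parameters. We therefore look at a whole neighbourhood of the point, at the scale of the wavelength.

\begin{prop}\label{prop:MH}
Let $H\in\fa$, $\mu\in\Lambda\setminus\{0\}$ and $\tau=\frac12\min_{w\in W}n(H,w\mu)$. There are a bounded nonconstant function $F$ on $\fa$ and a sequence of integers $t\to\infty$ along which
\[
t^\tau\varphi_{2t\mu}(a_{H+Y/t})\longrightarrow F(Y)\qquad\text{for every }Y\in\fa.
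\]
\end{prop}
In particular, near every point, Theorem \ref{thmB} gives the exact order of decay along these rays.

\begin{proof}
Let $\cO=\Ad(K)\mu\simeq K/K_\mu$, with its invariant probability measure. Since $\cO\cap\fa=W\mu$, \eqref{eq:conj} shows that $\cO\cap\fp_H$ is a finite disjoint union of orbits $\cO_q=\Ad(K_H)\nu_q$, with $\nu_q\in W\mu$. At a point $\nu\in W\mu\cap\cO_q$,
\begin{equation}\label{eq:clean}
T_\nu\cO=\bigoplus_{\ip{\alpha}{\nu}\neq0}\fp_\alpha,\qquad T_\nu\cO_q=T_\nu\cO\cap\fp_H.
\end{equation}
So $\cO_q$ has codimension $n_q=n(H,\nu)$ in $\cO$, and $\min n_q=2\tau$. We will show that there are constants $c_q\ne0$ and $|\zeta_q|=1$ such that, as $t\to\infty$,
\begin{equation}\label{eq:MH}
t^\tau\varphi_{2t\mu}(a_{H+Y/t})=\sum_{n_q=2\tau}c_q\zeta_q^t\int_{K_H}e^{2i\ip{Y}{\Ad(k)\nu_q}}\,dk+o(1).
\end{equation}
This suffices. Indeed, pass to a subsequence along which each $\zeta_q^t$ converges. The limit $F$, viewed as a function of $Y\in\fp_H$, is the Fourier transform of a nonzero measure carried by a sphere of positive radius. So it is bounded and nonconstant. Being $K_H$-invariant, it is also nonconstant on $\fa$.

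\emph{Noncompact type.} For $X=\Ad(k)\mu$, put
\[
\Phi_H(X)=\ip{\mu}{\mathsf H(a_Hk)},\qquad b_H(X)=\int_{K_\mu}e^{-\ip{\rho}{\mathsf H(a_Hkk')}}\,dk'>0.
\]
By \cite[Propositions 5.4, 5.6 and \S6]{DKV}, $\Phi_H$ is well defined on $\cO$, its critical set is $\bigcup\cO_q$, and its Hessian is nondegenerate transversally to this set. Both $\Phi_H$ and $b_H$ are $K_H$-invariant. By \eqref{eq:HC},
\[
\varphi_{2t\mu}(a_{H+Y/t})=\int_\cO e^{2it\Phi_H}\cdot b_{H+Y/t}\,e^{2it(\Phi_{H+Y/t}-\Phi_H)}\,dX.
\]
The amplitude converges in $C^\infty(\cO)$ to $b_He^{2i\partial_Y\Phi_H}$, where $\partial_Y$ acts on the parameter $H$. If $X\in\cO_q$, we can choose $k\in K_HN_K(\fa)$. Then $k^{-1}a_Hk\in\exp\fa$, and
\[
\mathsf H(a_{H+sY}k)=\mathsf H\bigl(\exp s\Ad(k^{-1})Y\bigr)+\Ad(k^{-1})H.
\]
The differential of $\mathsf H$ at $e$, restricted to $\fp$, is the orthogonal projection onto $\fa$. Hence $\partial_Y\Phi_H(X)=\ip{Y}{X}$. Stationary phase now gives \eqref{eq:MH}, because $\Phi_H$, $b_H$ and the determinant and signature of the transverse Hessian are constant on each $\cO_q$.

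\emph{Compact type.} Let $\pi=\pi_\mu$ and let $v$ be a unit highest weight vector. For $X=\Ad(k)\mu$ put $v_X=\pi(k)v$, which is well defined up to a phase. For $H\in\fa$ we have
\[
e^{2\ip{\mu}{\mathsf H(\exp(H)k)}}=\|\pi(\exp H)v_X\|^2=\ip{\pi(\exp2H)v_X}{v_X}.
\]
We insert this in \eqref{eq:HCc} for the weight $2t\mu$. Both sides are then entire in $H$, and we obtain the global formula
\[
\varphi_{2t\mu}(a_H)=\int_\cO f_H(X)^t\,dX,\qquad f_H(X)=\ip{\pi(a_H^2)v_X}{v_X}.
\]
The function $f_H$ is $K_H$-invariant. The map $\Ad(g)\mu\mapsto\C\pi(g)v$ is an equivariant embedding of the compact manifold $\Ad(G)\mu$ in projective space. Therefore
\begin{equation}\label{eq:modulus}
1-|f_H(X)|^2\asymp|\Ad(a_H^2)X-X|^2\asymp\dist(X,\fp_H)^2\asymp\dist\Bigl(X,\bigcup\cO_q\Bigr)^2,
\end{equation}
the last step by \eqref{eq:clean}. For $X\in\cO_q$, the vector $v_X$ is an eigenvector of $\pi(a_H^2)$ with eigenvalue $\zeta_q=e^{2i\ip{\nu_q}{H}}$. If $P$ is the orthogonal projection onto the corresponding eigenspace, then $|f_H(X)-\zeta_q|\le2\|(1-P)v_X\|^2$ for all $X\in\cO$. So, in normal coordinates $(X_0,Z)$ around $\cO_q$,
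\[
f_H=\zeta_q\bigl(1-Q_{X_0}(Z)+O(|Z|^3)\bigr),
\]
where $Q_{X_0}$ is a complex quadratic form. Its real part is positive definite by \eqref{eq:modulus}. Moreover $f_{H+Y/t}=f_H+t^{-1}\partial_Yf_H+O(t^{-2})$, and on $\cO_q$,
\[
\partial_Yf_H(X_0)=2i\zeta_q\ip{\pi(Y)v_{X_0}}{v_{X_0}}=2i\zeta_q\ip{Y}{X_0}.
\]
By \eqref{eq:modulus}, $|f_{H+Y/t}|^t\le Ce^{-ct|Z|^2}$ near $\cO_q$, and $f_{H+Y/t}^t$ is exponentially small away from $\bigcup\cO_q$. We replace $Z$ by $Z/\sqrt t$ and use dominated convergence. The contribution of $\cO_q$ is a positive constant times
\[
t^{-n_q/2}\zeta_q^t\left(\int_{\cO_q}e^{2i\ip{Y}{X_0}}\int e^{-Q_{X_0}(Z)}\,dZ\,dX_0+o(1)\right).
\]
The Gaussian integral is nonzero, and it is independent of $X_0$ by invariance. This proves \eqref{eq:MH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(2)]
We may assume $g=a_H$. Put $\kappa=\kappa(g)$ and $r=\lfloor\kappa\rfloor$. By \eqref{eq:fund}, there is a fundamental weight $\mu$ for which $\tau=\kappa$. Let $F$ be given by Proposition \ref{prop:MH}. We have $\Delta_h^{r+1}F(Y)\ne0$ for some $h,Y\in\fa$. Otherwise $F$ would be a bounded polynomial on every arithmetic progression, hence constant. For a function $\varphi$ on $G$, put
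\[
L_t(\varphi)=t^\kappa\log t\sum_{j=0}^{r+1}(-1)^j\binom{r+1}{j}\varphi(a_{H+(Y+jh)/t}).
\]
The sequence $L_t(\varphi_{2t\mu})$ is unbounded. So the bounded linear forms $c\mapsto L_t(\sum_pc_p\varphi_{2p\mu})$ on $\ell^1(\N)$ have unbounded norms. By the Banach--Steinhaus theorem, there is $c\in\ell^1(\N)$ on which they are unbounded. Writing $c$ as a combination of four nonnegative sequences, we may assume $c\ge0$. Then $\varphi=\sum c_p\varphi_{2p\mu}$ is bi-invariant and positive-definite. If it were of class $C^{\kappa'}$ near $g$ with $\kappa<\kappa'<r+1$, we would have $L_t(\varphi)=O(t^{\kappa-\kappa'}\log t)$, a contradiction.
\end{proof}

\section{Uniform bounds on spherical functions}\label{sec:uniform}
Put $k_\alpha=m(\alpha)/2$. In addition to the two cases considered so far, we allow a \emph{flat case}. There $\sn(t)=t$, $\Sigma$ is any root system in a Euclidean space $\fa$, and $k\ge0$ is any $W$-invariant function on $\Sigma$. The root system need not be reduced, crystallographic or spanning. In all three cases, let $s_\alpha$ be the reflection associated with $\alpha$, and put
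\begin{gather*}
D_\xi=\partial_\xi+\sum_{\alpha\in\Sigma^+}k_\alpha\,\alpha(\xi)\frac{\sn'\alpha(x)}{\sn\alpha(x)}(1-s_\alpha),\qquad
\delta(x)=\prod_{\alpha\in\Sigma^+}|\sn\alpha(x)|^{2k_\alpha},\\
V(\lambda)=\prod_{\alpha\in\Sigma^+}(1+|\ip{\alpha}{\lambda}|)^{k_\alpha},\qquad
\Theta(x,\lambda)=\sum_{w\in W}\prod_{\alpha\in\Sigma^+}\bigl(1+|\sn(\alpha(x))\ip{\alpha}{w\lambda}|\bigr)^{-k_\alpha}.
\end{gather*}
We have $D_\xi(u\circ w^{-1})=(D_{w^{-1}\xi}u)\circ w^{-1}$ for $w\in W$. The objects of the flat case attached to a root system $R$ are denoted by $W_R$, $D^R_\xi$, $\delta_R$, $V_R$ and $\Theta_R$.

\subsection{The Dunkl transform}
We use the following facts from \cite{dJ}. The Dunkl kernel $E_R$ is entire on $\fa_\C\times\fa_\C$, and is determined by $D^R_\xi E_R(\cdot,y)=\ip{\xi}{y}E_R(\cdot,y)$ and $E_R(0,y)=1$. It satisfies $E_R(tx,y)=E_R(x,ty)$, and $|E_R(ix,\zeta)|\le Ce^{|x||\Ima\zeta|}$ for real $x$. The transform
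\[
\cF f(\zeta)=c_R\int f(x)E_R(-ix,\zeta)\delta_R(x)\,dx
\]
preserves the Schwartz space and is unitary on $L^2(\delta_R)$. Its inverse has kernel $c_RE_R(ix,\zeta)$. We have $\cF D^R_\xi f=i\ip{\xi}{\cdot}\cF f$ and $D^R_\xi\cF f=-i\cF(\ip{\xi}{\cdot}f)$. Each $D_\xi^R$ is skew-symmetric on $L^2(\delta_R)$, and $D^R_\xi(\chi f)=\chi D^R_\xi f+(\partial_\xi\chi)f$ when $\chi$ is $W_R$-invariant.

\begin{theorem}\label{thm:dunkl}
For every root system $R$ and every $k\ge0$, there is $C>0$ such that $|E_R(ix,\lambda)|\le C\,\Theta_R(x,\lambda)$ for all $x,\lambda\in\fa$.
\end{theorem}

The proof is by induction on the rank, and is completed in Section \ref{sec:end}. We first show that multiplication by a smooth function does not move frequencies far from their $W_R$-orbit. This is a weighted form of the support property of Dunkl translations found in \cite{DH}.

Let $\Gamma\subset\fa$ be a nonempty finite $W_R$-invariant set. Let $\varrho$ be the convolution of $1+\dist(\cdot,\Gamma)$ with a smooth radial probability density supported in the unit ball. Then $\varrho$ is smooth, $W_R$-invariant and $1$-Lipschitz, and
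\[
\max(1,\dist(\cdot,\Gamma))\le\varrho\le2+\dist(\cdot,\Gamma).
\]
For $N\in\N$, put $\|f\|_N=\|\varrho^N\cF f\|_{L^2(\delta_R)}$.

\begin{lem}\label{lem:mult}
For Schwartz functions $b$ and $f$, we have $\|bf\|_N\le C\|f\|_N$. The constant depends only on $N$ and on a Schwartz seminorm of $b$, and not on $\Gamma$.
\end{lem}
\begin{proof}
By ordinary Fourier inversion applied to $b$, it suffices to prove that $\|e^{i\ip{\eta}{\cdot}}f\|_N\le(1+|\eta|)^N\|f\|_N$ for $\eta\in\fa$. Put $f_t=e^{it\ip{\eta}{\cdot}}f$, so that $\partial_t\cF f_t=-D^R_\eta\cF f_t$. By skew-symmetry and the Leibniz rule,
\[
\frac{d}{dt}\|f_t\|_N^2=\int\partial_\eta(\varrho^{2N})\,|\cF f_t|^2\,\delta_R\le2N|\eta|\,\|f_t\|_N\|f_t\|_{N-1}.
\]
Since $\|f_t\|_0=\|f\|_0$ and $\|f\|_{N-1}\le\|f\|_N$, induction on $N$ gives $\|f_t\|_N\le(1+t|\eta|)^N\|f\|_N$ for $t\ge0$.
\end{proof}

\subsection{From \texorpdfstring{$L^2$}{L2} bounds to pointwise bounds}
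We consider functions $u\in C^\infty(\fa)$ satisfying, for some $\lambda\in\fa$ and some constants $c_w(\xi)$,
\begin{equation}\label{eq:eigen}
D_\xi u=i\ip{\lambda}{\xi}u+\sum_{w\in W}c_w(\xi)\,u\circ w,\qquad|c_w(\xi)|\le A|\xi|\qquad(\xi\in\fa).
\end{equation}
When $\sn=\sin$, we also require that $u$ be invariant under translation by $\pi\alpha^\vee$ for all $\alpha\in\Sigma$, where $\alpha^\vee=2\alpha/\ip{\alpha}{\alpha}$.

\begin{prop}\label{prop:loc}
Let $x_0\in\fa$ and $A>0$. Assume that Theorem \ref{thm:dunkl} holds for the root system $R=\{\alpha\in\Sigma:\sn\alpha(x_0)=0\}$. Then there are a neighbourhood of $x_0$ and $C>0$ such that every pair $(u,\lambda)$ as in \eqref{eq:eigen} satisfies, on this neighbourhood,
\[
|u(x)|\le C\,\Theta(x,\lambda)\,V(\lambda)\,\|u\|_{L^2(\{|y|\le|x_0|+1\},\,\delta)}.
\]
\end{prop}
\begin{proof}
Let $B$ be a ball centered at $0$, of radius at most $1$, and so small that on its closure
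\begin{equation}\label{eq:local}
|\sn\alpha(x_0+x)|\asymp|\alpha(x)|\quad(\alpha\in R),\qquad|\sn\alpha(x_0+x)|\asymp1\quad(\alpha\notin R).
\end{equation}
Put $u_w(x)=u(w^{-1}(x_0+x))$ and $\mathcal N=\sum_{w\in W}\|u_w\|_{L^2(B,\delta_R)}$. By \eqref{eq:local} and the $W$-invariance of $\delta$, $\mathcal N$ is at most a constant times the norm of $u$ in the statement.

For every root $\alpha$, we have $u(w^{-1}s_\alpha(x_0+x))=u_{s_\alpha w}(x)$. If $\alpha\in R$, this is also $u_w(s_\alpha x)$, because $s_\alpha x_0=x_0-\alpha(x_0)\alpha^\vee$ differs from $x_0$ by zero or by a period. The function $(\sn'/\sn)(\alpha(x_0+x))$ is smooth on $\overline B$ for $\alpha\notin R$. For $\alpha\in R$, it differs from $1/\alpha(x)$ by a smooth function. Hence \eqref{eq:eigen} and the equivariance of $D_\xi$ give, on $B$,
\begin{equation}\label{eq:system}
\bigl(D^R_\xi-i\ip{w\lambda}{\xi}\bigr)u_w=\sum_{w'\in W}b^\xi_{w,w'}\,u_{w'}.
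\end{equation}
For $|\xi|=1$, the functions $b^\xi_{w,w'}$ are bounded in $C^\infty(\overline B)$, independently of $u$ and $\lambda$.

We use the norms $\|\cdot\|_N$ attached to $\Gamma=W\lambda$. The point is that this one weight serves for all the components, since $\varrho(\zeta)\le2+|\zeta-w\lambda|$ for every $w$. Let $\chi,\chi'\in C_c^\infty(B)$ be radial, with $\chi'=1$ on the support of $\chi$. Letting $\xi$ run over an orthonormal basis, we get
\begin{align*}
\|\chi u_w\|_{N+1}&\le2\|\chi u_w\|_N+\sum_\xi\bigl\|(D^R_\xi-i\ip{w\lambda}{\xi})(\chi u_w)\bigr\|_N\\
&\le C\sum_{w'\in W}\|\chi'u_{w'}\|_N.
\end{align*}
The second inequality follows from \eqref{eq:system}, the Leibniz rule and Lemma \ref{lem:mult}. Iterating with nested cutoffs, we obtain $\|\chi u_w\|_N\le C_N\mathcal N$ for every $N$.

Take $\chi=1$ on $\frac12B$, and let $x\in\frac12B$. We apply the inversion formula to $\chi u_e$, then the Cauchy--Schwarz inequality and Theorem \ref{thm:dunkl} for $R$. Since $\delta_R\le V_R^2$, we get
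\[
|u(x_0+x)|\le C_N\,\mathcal N\left(\int\varrho(\zeta)^{-2N}V_R(\zeta)^2\,\Theta_R(x,\zeta)^2\,d\zeta\right)^{1/2}.
\]
As $|x|\le1$, there is $M$ depending only on $R$ and $k$ such that
\[
V_R(\zeta)\Theta_R(x,\zeta)\le C(1+|\zeta-\zeta'|)^MV_R(\zeta')\Theta_R(x,\zeta')\qquad(\zeta,\zeta'\in\fa).
\]
We take for $\zeta'$ the point of $W\lambda$ nearest to $\zeta$, and $N>M+\dim\fa$. Using also the $W_R$-invariance of $V_R$, we find
\[
|u(x_0+x)|\le C\,\mathcal N\sum_{w\in W}V_R(w\lambda)\prod_{\alpha\in R^+}\bigl(1+|\alpha(x)\ip{\alpha}{w\lambda}|\bigr)^{-k_\alpha}.
\]
Finally, $V_R(w\lambda)=V(\lambda)\prod_{\alpha\in\Sigma^+\setminus R}(1+|\ip{\alpha}{w\lambda}|)^{-k_\alpha}$. By \eqref{eq:local}, the last sum is therefore comparable to $V(\lambda)\Theta(x_0+x,\lambda)$.
\end{proof}

\subsection{Eigenfunctions and their \texorpdfstring{$L^2$}{L2} norms}
We recall what we need from the theory of Heckman and Opdam \cite{HS,Op}, for the root system $2\Sigma$ with multiplicities $k_\alpha$. The Cherednik operators are
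\[
T_\xi=\partial_\xi+\sum_{\alpha\in\Sigma^+}k_\alpha\,\alpha(\xi)\bigl(\coth\alpha(x)\,(1-s_\alpha)-s_\alpha\bigr).
\]

In noncompact type, there is a unique analytic function $\mathsf G_\zeta$ on $\fa$ with $T_\xi\mathsf G_\zeta=i\ip{\zeta}{\xi}\mathsf G_\zeta$ and $\mathsf G_\zeta(0)=1$ (our parameter differs from that of \cite{Op} by a factor $i$). It is entire in $\zeta\in\fa_\C$, and by \cite[\S\S3, 6]{Op} and \cite{HS},
\begin{equation}\label{eq:G}
|\mathsf G_\zeta(x)|\le Ce^{|x||\Ima\zeta|},\qquad\varphi_\zeta(a_x)=\frac1{|W|}\sum_{w\in W}\mathsf G_\zeta(wx).
\end{equation}
Opdam's Plancherel formula \cite[\S9]{Op} states that, for $f\in C_c^\infty(\fa)$,
\begin{equation}\label{eq:planch}
\|f\|_{L^2(\delta)}^2=c\int_{\fa^+}\sum_{w\in W}\Bigl|\int f(x)\mathsf G_\zeta(w^{-1}x)\delta(x)\,dx\Bigr|^2\,|\mathbf c(\zeta)|^{-2}\,d\zeta.
\end{equation}
Here $\fa^+$ is the positive chamber and $\mathbf c$ is Harish-Chandra's function. The integrand is $W$-invariant in $\zeta$, so we may integrate over all of $\fa$ after changing $c$. Indeed, for a simple root $\alpha$, the relation $s_\alpha T_\xi-T_{s_\alpha\xi}s_\alpha=-c_\alpha\alpha(\xi)$, with $c_\alpha>0$, gives
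\[
\mathsf G_{s_\alpha\zeta}=\frac{zs_\alpha+c_\alpha}{z+c_\alpha}\,\mathsf G_\zeta,\qquad z=i\ip{\zeta}{\alpha^\vee},
\]
and this element of the group algebra of $W$ is unitary for real $\zeta$.

\begin{lem}\label{lem:L2}
Let $u_\zeta=E_\Sigma(i\,\cdot,\zeta)$ in the flat case, and $u_\zeta=\mathsf G_\zeta$ in noncompact type. For $A>0$, there is $C>0$ such that
\[
\|u_\lambda\|_{L^2(\{|x|\le A\},\,\delta)}\le C\,V(\re\lambda)^{-1}\qquad\text{whenever }|\Ima\lambda|\le A.
\]
\end{lem}
In the flat case with $\lambda$ real, this also follows from the heat kernel bounds of \cite{ADH}. A maximum principle in the spectral parameter, as in the proof below, is also used in \cite{BMMP}.

\begin{proof}
Let $f$ be smooth and supported in $\{|x|\le A\}$, with $\|f\|_{L^2(\delta)}=1$. Put $F(\zeta)=\int fu_\zeta\,\delta$. By duality, it suffices to bound $F(\lambda)$. Fix an integer $p\ge\max(1,\max k_\alpha)$ and put
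\[
\Pi(\zeta)=\prod_{\alpha\in\Sigma^+}\sin^p\ip{\alpha}{\zeta}.
\]
On $\fa$, the Plancherel density is at least $c\,\Pi^2V^2$. This is clear in the flat case, where the density is $\delta$. In noncompact type it follows from the Gindikin--Karpelevich formula, which gives
\[
|\mathbf c(\zeta)|^{-2}\asymp\prod_\alpha\ip{\alpha}{\zeta}^2(1+|\ip{\alpha}{\zeta}|)^{m(\alpha)+m(2\alpha)-2},
\]
the product being over the indivisible positive roots. By the unitarity of $\cF$, or by \eqref{eq:planch}, we get $\|F\Pi V\|_{L^2(\fa)}\le C$.

The entire function $F\Pi$ is bounded on $\fa$, and its exponential type is bounded independently of $f$. By the Paley--Wiener theorem,
\[
(F\Pi)(\lambda)=\int_\fa(F\Pi)(\zeta)\,\psi(\lambda-\zeta)\,d\zeta,
\]
where $\psi$ is the Fourier transform of a fixed test function. The function $\psi$ decreases rapidly on horizontal strips, and $V(\re\lambda)\le C(1+|\re\lambda-\zeta|)^{\sum k_\alpha}V(\zeta)$. So the Cauchy--Schwarz inequality gives $|(F\Pi)(\lambda)|\le CV(\re\lambda)^{-1}$ on any given strip.

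To remove $\Pi$, fix $\eta\in\fa$ orthogonal to no root. The number of zeros of $z\mapsto\Pi(\lambda+z\eta)$ in $|z|\le3$ is bounded independently of $\lambda$. So there is a circle $|z|=r$, with $1\le r\le2$, whose distance to all the zeros is bounded below. On this circle $|\Pi(\lambda+z\eta)|\ge c$, hence $|F(\lambda+z\eta)|\le CV(\re\lambda)^{-1}$. The maximum principle gives the same bound at $z=0$.
\end{proof}

\begin{lem}\label{lem:cpt}
In compact type, let $\mu\in\Lambda$. The function $x\mapsto\varphi_\mu(a_x)$ is a sum of at most $|W|$ periodic functions $u$, each of which satisfies \eqref{eq:eigen} for some $\lambda\in W(\mu+\rho)$ and a fixed $A$. On a fundamental domain for the periods, $\|u\|_{L^2(\delta)}\le CV(\lambda)^{-1}$, with $C$ independent of $\mu$.
\end{lem}
\begin{proof}
The function $x\mapsto\varphi_\mu(\exp x)$ is a multiple of the Heckman--Opdam polynomial of index $\mu$ \cite{HS}. By \cite[\S2]{Op}, it is a linear combination $\sum_{\nu\in W\mu}c_\nu\mathsf E_\nu$ of nonsymmetric polynomials. The exponents of $\mathsf E_\nu$ lie in the lattice generated by $\Lambda$, and $T_\xi\mathsf E_\nu=\ip{\lambda}{\xi}\mathsf E_\nu$ for some $\lambda\in W(\mu+\rho)$. The functions $u(x)=c_\nu\mathsf E_\nu(ix)$ are mutually orthogonal for the weight $\delta$ on a fundamental domain. They have the required periods, and they satisfy
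\[
D_\xi u=i\ip{\lambda}{\xi}u+i\sum_{\alpha\in\Sigma^+}k_\alpha\,\alpha(\xi)\,u\circ s_\alpha.
\]
By orthogonality, the integration formula for $G=K\exp(i\fa)K$ and the Schur relations,
\[
\|u\|^2_{L^2(\delta)}\le C\|\varphi_\mu\|_{L^2(G)}^2=C/\dim\pi_\mu.
\]
Exactly $m(\alpha)$ positive roots of $\fg_\C$ restrict to a given $\alpha\in\Sigma^+$. Weyl's dimension formula therefore gives $\dim\pi_\mu\asymp V(\mu)^2\asymp V(\lambda)^2$.
\end{proof}

\subsection{Proofs of the uniform estimates}\label{sec:end}
\begin{proof}[Proof of Theorem \ref{thm:dunkl}]
We work in the flat case with a root system $\Sigma$, by induction on its rank. If $\Sigma$ is empty, then $E_\Sigma(ix,\lambda)=e^{i\ip{x}{\lambda}}$ and there is nothing to prove. In general, the orthogonal complement of the span of $\Sigma$ contributes a factor of modulus one, so we may assume that $\Sigma$ spans $\fa$. The case $x=0$ is trivial. Both sides are unchanged by $(x,\lambda)\mapsto(tx,\lambda/t)$, so we may assume $|x|=1$.

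For a unit vector $x_0$, the roots vanishing at $x_0$ form a system of smaller rank. So Proposition \ref{prop:loc} applies to $u=E_\Sigma(i\,\cdot,\lambda)$. With Lemma \ref{lem:L2}, it gives the bound in a neighbourhood of $x_0$, uniformly in $\lambda$. Finitely many such neighbourhoods cover the unit sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Proposition \ref{prop:loc} now applies at every point. Note that, when the numbers $\sn\alpha(x)$ stay bounded, a bounded change of $\lambda$ alters $\Theta(x,\lambda)$ by a bounded factor. Also, $\Theta$ is $W$-invariant in each variable.

In noncompact type, $\mathsf G_\lambda$ satisfies \eqref{eq:eigen} with parameter $\re\lambda$, the bounded imaginary part being absorbed into $c_e(\xi)$. We cover the ball $\{|x|\le A\}$ by finitely many neighbourhoods given by Proposition \ref{prop:loc}. Lemma \ref{lem:L2}, applied on a larger ball, gives $|\mathsf G_\lambda(x)|\le C\Theta(x,\lambda)$. We conclude by \eqref{eq:G}.

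In compact type, we cover a fundamental domain for the periods in the same way, and apply Proposition \ref{prop:loc} to each function in Lemma \ref{lem:cpt}. This gives $|\varphi_\mu(a_x)|\le C\Theta(x,\mu+\rho)\le C'\Theta(x,\mu)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
By the Bochner--Godement theorem, it suffices to treat a positive-definite spherical function $\varphi_\lambda$. For $t\ge1$, put
\[
M(H,t)=\max_{\nu\ne0}\prod_{\substack{\alpha\in\Sigma^+\\ \ip{\alpha}{\nu}\ne0}}\bigl(1+t|\sn\alpha(H)|\bigr)^{-m(\alpha)/2}.
\]
We must bound $\Delta_h^Nf(H)$ by $CM(H,1/|h|)$. The function $M(H,t)$ is nonincreasing in $t$, while $t^NM(H,t)$ is nondecreasing. On bounded sets, $M(H',t)\asymp M(H,t)$ when $|H'-H|=O(1/t)$.

Let $t=1+|\re\lambda|$. Theorem \ref{thmB} and \eqref{eq:fund} give $|f(H)|\le CM(H,t)$ on bounded sets. If $t\ge1/|h|$, we apply this to each term of $\Delta^N_hf(H)$, and the result follows.

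Suppose now that $t\le1/|h|$. On $G/K$, the function $\varphi_\lambda$ is an eigenfunction of the Laplacian with eigenvalue $O(t^2)$. By interior elliptic estimates, its derivatives of order at most $N$ at $a_HK$ are bounded by $Ct^N$ times its supremum on the ball of radius $1/t$ around that point. A shortest geodesic from $a_HK$ to a $K$-orbit is normal to the orbit of $a_HK$. So by \eqref{eq:conj}, each point of this ball is in the orbit of some $a_{H'}K$ with $|H'-H|\le1/t$. Hence the derivatives of $f$ of order $N$ at $H$ are $O(t^NM(H,t))$. The same holds along the segment from $H$ to $H+Nh$, and therefore
\[
|\Delta^N_hf(H)|\le C(t|h|)^NM(H,t)\le CM(H,1/|h|).\qedhere
\]
\end{proof}

\end{document}
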